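\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\ww}{\mathrm{w}}
\newcommand{\pp}{\mathrm{p}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spn}{\operatorname{span}}

\title{Toric manifolds with no extremal metric in any K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a projective toric manifold always carries an extremal K\"ahler metric in at least one K\"ahler class, as is known for surfaces. We prove that this fails in every dimension $n\geq3$. In our examples all K\"ahler classes are relatively K-unstable, and they remain so after blowing up fixed points and after introducing weights of bounded oscillation. The proof shows that the whole K\"ahler cone of a toric manifold can be confined, up to scale, to an arbitrarily small neighbourhood of any convex body equipped with any boundary measure.

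Using the existence theory for weighted cscK metrics, we also show that every projective toric manifold, including these examples, is the fiber of a toric bundle which does admit an extremal metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a projective toric manifold of complex dimension $n$, with compact torus $\T$ and fan $\Sigma$ in $\R^n$. K\"ahler classes on $X$ correspond to polytopes $Q\subset\R^n$ with outer normal fan $\Sigma$, taken up to translation. We call any $n$-dimensional polytope \emph{rational} if each facet $F$ has a primitive outer normal $u_F\in\Z^n$. Such a polytope carries the boundary measures
\begin{equation}\label{e:sigma}
\sigma_Q:=\sum_F \frac{1}{|u_F|}\,\mathcal{H}^{n-1}|_F,\qquad \bar\sigma_Q:=\frac{\sigma_Q}{\sigma_Q(\partial Q)},
\end{equation}
where $\mathcal H^{n-1}$ is the Euclidean area.

Given a $\T$-invariant K\"ahler metric $\omega$ with moment polytope $Q$, let $(H_{ij})$ be the Gram matrix of the generators of $\T$, seen as a function on $Q$. For a weight $\vv\in C^\infty(Q,\R_{>0})$, Lahdili's weighted scalar curvature \cite{Lah} is given by the Abreu type formula $\Scal_\vv(\omega)=-\sum_{i,j}\partial_i\partial_j(\vv H_{ij})$, see \cite{Abr,Lah}. For a second weight $\ww\in C^\infty(Q,\R_{>0})$, the metric is \emph{$(\vv,\ww)$-extremal} if
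\begin{equation}\label{e:extremal}
\Scal_\vv(\omega)=\ell\,\ww\quad\text{for some affine function }\ell.
\end{equation}
Three cases are worth keeping in mind. In the last two, $\zeta$ is a positive affine function on $Q$.
\begin{enumerate}
\item[(a)] $\vv=\ww=1$ gives Calabi's extremal metrics.
\item[(b)] $\vv=\zeta^{1-2n}$, $\ww=\zeta^{-1-2n}$ and $\ell$ constant gives conformally K\"ahler Einstein--Maxwell metrics \cite{Lah}.
\item[(c)] $\vv=\zeta^{-n-1}$, $\ww=\zeta^{-n-3}$ gives, in an integral class, extremal Sasaki structures on the associated circle bundle \cite{AC}.
\end{enumerate}
The obstruction to \eqref{e:extremal} is the relative Donaldson--Futaki functional
\begin{equation}\label{e:F}
\F_{\vv,\ww}(f):=2\int_{\partial Q}f\,\vv\,d\sigma_Q-\int_Q f\,\ell_{\vv,\ww}\,\ww\,dx ,
\end{equation}
where $\ell_{\vv,\ww}$ is the unique affine function for which $\F_{\vv,\ww}$ vanishes on affine functions. We call \emph{crease} a function $f=\max(0,g)$ with $g$ affine.

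For one given class the existence problem is well understood. It is governed by coercivity of the Mabuchi energy (see \cite{CC}, and \cite{AJL,DJL,HL,JP} for weights) and, for a polarization, by uniform K-stability \cite{BJ,Tru}. These results do not say whether a good class exists at all. We consider the following question: \emph{does every projective toric manifold admit an extremal metric in some K\"ahler class?} The answer is negative.

\begin{theorem}\label{t:main}
For every $n\geq3$ there is a projective toric manifold $X$ of dimension $n$ which admits no extremal K\"ahler metric, in any K\"ahler class.

More precisely, given $\Lambda\geq1$, one can choose $X$ so that the following holds. Let $X'$ be $X$, or any manifold obtained from $X$ by successive blow-ups of $\T$-invariant submanifolds of codimension at least $3$. Then:
\begin{itemize}
\item[(i)] $\mathrm{Aut}^0(X')=\T^{\mathbb C}$;
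\item[(ii)] for every K\"ahler class on $X'$ and all weights such that $\max\vv\leq\Lambda\min\vv$ and $\max\ww\leq\Lambda\min\ww$, some crease $f$ satisfies $\F_{\vv,\ww}(f)<0$, and the class contains no $(\vv,\ww)$-extremal metric.
\end{itemize}
\end{theorem}

The bound $n\geq3$ is optimal, because every toric surface has an extremal class (Wang--Zhou \cite{WZ}; see also \cite{APS}). In higher dimension, every Bott manifold has one \cite{BCT}, and existence passes to resolutions of Fano type \cite{BJT}. Manifolds with no extremal metric at all go back to Levine \cite{Lev} and Burns--de Bartolomeis \cite{BdB}, but their examples are not toric. The earlier negative results that we know in the toric case concern particular classes: Donaldson \cite{Don} and Wang--Zhou \cite{WZ} found unstable classes on toric surfaces, and Hwang--Sato--Yotsutani \cite{HSY} found toric Fano manifolds whose anticanonical class is not extremal. To our knowledge, the question above was open in every dimension $n\geq3$.

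\smallskip

One step of our argument resembles the treatment of weights by Di Nezza, Jubert and Lahdili \cite[Section 5]{DJL}. They use the linear dependence of the functionals on the weights to carry an inequality from one pair of weights to the neighbouring ones. We use linearity in the two measures $\vv\,\sigma_Q$ and $\ww\,dx|_Q$, which are all that \eqref{e:F} sees. This lets the class and the manifold vary along with the weights, and it allows limits as singular as a Dirac mass. What remains is to find manifolds \emph{all} of whose classes are close to one unstable pair of measures.

For a smooth projective fan $\Sigma$, let $\Pol(\Sigma)$ be the set of rational polytopes $Q$ with the following property: whenever $a,b$ generate a two-dimensional cone of $\Sigma$, some point of $Q$ maximizes both $\langle a,\cdot\rangle$ and $\langle b,\cdot\rangle$. This set contains the polytopes of all K\"ahler classes on $X_\Sigma$, and it is invariant under the homotheties $x\mapsto\lambda x+x_0$, $\lambda>0$.

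\begin{theorem}\label{t:thin}
Let $n\geq3$, let $K\subset\R^n$ be a convex body and let $\sigma$ be a probability measure on $\partial K$. There are smooth projective fans $\Sigma_k$ with the following property. For any choice of $Q_k\in\Pol(\Sigma_k)$, normalized to have the volume and the barycenter of $K$, we have
\[
Q_k\to K\ \text{ in the Hausdorff distance},\qquad \bar\sigma_{Q_k}\to\sigma\ \text{ weakly}.
\]
\end{theorem}

The closest earlier result we know is that of Fujino--Sato \cite{FS}, who constructed projective toric manifolds on which every nontrivial nef line bundle is big. In numerical analysis, Chon\'e--Le Meur \cite{CLM} observed a related phenomenon: a prescribed mesh can support too few convex functions.

The proof of Theorem \ref{t:thin} has two parts. We first approximate $(K,\sigma)$ by a polytope $P$ whose normal fan supports only the homothetic copies of $P$. An arbitrary resolution of this fan would destroy that rigidity. We therefore insert long two-dimensional cones, each ending very close to the interior of a lower-dimensional cone, and use them to force support functions to be almost linear on the original cones. When $n\geq3$ these long cones can be taken smooth, so that they survive the resolution. Theorem \ref{t:main} follows by taking for $K$ a ball and for $\sigma$ a Dirac mass.

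\subsubsection*{Instability of all polarizations}
The obstruction in Theorem \ref{t:main} is algebraic and is also visible on the energy.

\begin{corollary}\label{c:unstable}
Let $X'$ be as in Theorem \ref{t:main}. Every polarization of $X'$ is relatively K-unstable, and the relative Mabuchi energy is unbounded from below in every K\"ahler class.
\end{corollary}

\subsubsection*{Extremal fibrations with prescribed fiber}
The same comparison of weights gives an existence result. Here we use the analytic theorem of \cite{DJL}, which is not needed for Theorem \ref{t:main}.

\begin{theorem}\label{t:fiber}
Let $X$ be a projective toric manifold of dimension $n$ and let $\alpha$ be a K\"ahler class on $X$. For all large $N$, there is a toric bundle $Y\to(\PP^N)^{n+1}$ with fiber $X$ and an extremal metric on $Y$ whose class restricts to $\alpha$ on the fibers.

In particular, a compact extremal K\"ahler manifold can be a holomorphic fiber bundle whose fiber admits no extremal metric.
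\end{theorem}

\subsection{Organisation of the paper}
Section \ref{s:approx} constructs the rigid approximating polytopes. Section \ref{s:fans} builds the smooth fans and proves Theorem \ref{t:thin}. We deduce Theorem \ref{t:main} in Section \ref{s:non}. Corollary \ref{c:unstable} and Theorem \ref{t:fiber} are proved in Section \ref{s:app}.

\section{Approximation by indecomposable polytopes}\label{s:approx}

For a nonempty compact convex set $Q\subset\R^n$ and $u\in\R^n$, write
\[
h_Q(u):=\max_{x\in Q}\langle u,x\rangle,\qquad Q^u:=\{x\in Q\ :\ \langle u,x\rangle=h_Q(u)\}.
\]
We will use two elementary facts.
\begin{itemize}
\item[(F1)] Let $\tau$ be the cone generated by $u_1,\dots,u_s$. Then $h_Q$ is linear on $\tau$ if and only if $\bigcap_iQ^{u_i}\neq\emptyset$. In that case $Q^c=\bigcap_iQ^{u_i}$ for every $c$ in the relative interior of $\tau$.
\item[(F2)] If $Q_k\to Q$, $u_k\to u$ and $x_k\in Q_k^{u_k}$, then every limit point of $(x_k)$ lies in $Q^u$.
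\end{itemize}
For (F1), write $c=\sum t_iu_i$ with all $t_i>0$, and examine the equality case of $h_Q(c)\leq\sum t_ih_Q(u_i)$. Fact (F2) follows from the locally uniform convergence $h_{Q_k}\to h_Q$.

\begin{define}
A polytope $P$ is \emph{indecomposable} if every nonempty compact convex set $Q$ such that $h_Q$ is linear on each cone of the normal fan of $P$ has the form $\lambda P+x_0$ with $\lambda\geq0$.
\end{define}

This section proves the following statement.

\begin{prop}\label{p:approx}
Let $n\geq 3$ and let $(K,\sigma)$ be as in Theorem \ref{t:thin}. There are indecomposable polytopes $P_j$ with rational vertices such that $P_j\to K$ and $\bar\sigma_{P_j}\to\sigma$.
\end{prop}

\subsection{A criterion for indecomposability}
The next lemma is an instance of the classical argument by chains of triangles, due to Shephard \cite{She} and McMullen \cite{McM}.

\begin{lemma}\label{l:indec}
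Let $P$ be a polytope of dimension $n\geq3$ and let $F_1,\dots,F_m$ be pairwise disjoint facets. If all other facets are simplices, then $P$ is indecomposable.
\end{lemma}

\begin{proof}
Let $Q$ be as in the definition. By (F1), for each vertex $y$ of $P$ there is $q_y\in Q$ with $h_Q=\langle\cdot,q_y\rangle$ on the normal cone $C_y$. If $[y,y']$ is an edge, then $q_y-q_{y'}$ is orthogonal to $C_y\cap C_{y'}$ and pairs nonnegatively with $C_y$. Hence $q_y-q_{y'}=\lambda_{yy'}(y-y')$ with $\lambda_{yy'}\geq0$. Summing around a triangular face shows that its three edges have the same coefficient.

Call \emph{ordinary} the facets other than the $F_j$. They are simplices of dimension at least $2$, so the coefficient is constant on the edges of each of them. Two ordinary facets sharing a face of dimension $n-2\geq1$ have the same constant.

The $F_j$ are disjoint contractible polyhedra in the sphere $\partial P$, whose dimension is at least $2$. By Alexander duality their complement is connected. It stays connected when the faces of dimension at most $n-3$ are removed. Thus any two ordinary facets are joined by a chain of ordinary facets in which consecutive members share a face of dimension $n-2$, and all ordinary facets have the same constant $\lambda$.

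Every edge lies in at least two facets, and at most one of them is an $F_j$. So all edges have coefficient $\lambda$, and $q_y-\lambda y=x_0$ does not depend on $y$. This gives $Q=\lambda P+x_0$.
\end{proof}

\subsection{Prescribing the boundary measure}
By \eqref{e:sigma}, a facet with a long primitive normal has little mass. This allows us to put the boundary measure wherever we wish.

\begin{proof}[Proof of Proposition \ref{p:approx}]
Approximate $K$ by smooth strictly convex bodies, and transport $\sigma$ by radial projection from an interior point. On such a body the boundary points with rational normal direction are dense. By a diagonal argument we may therefore assume that $K$ is smooth and strictly convex, and that
\[
\sigma=\sum_{j=1}^m c_j\delta_{p_j},\qquad c_j>0,
\]
where the $p_j$ are distinct and have primitive integral outer normals $u_j$.

For small $t>0$, choose rational hyperplanes $\Pi_j$ orthogonal to $u_j$ which cut off disjoint caps around the $p_j$. We choose them so that the sections $D_j:=K\cap\Pi_j$ satisfy
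\[
\mathcal H^{n-1}(D_j)=(1+o(1))\,t\,c_j|u_j|\qquad\text{as }t\to0 .
\]
Let $K_t$ be $K$ with the open caps removed. Then $K_t\to K$ and $D_j\to\{p_j\}$. Put $A:=t^{-2}\mathcal H^{n-1}(\partial K)$.

Choose a finite set $V=V_0\cup V_1\cup\dots\cup V_m$, with $V_0$ in the interior of $K_t$ and $V_j$ in the relative interior of $D_j$ for $j\geq1$. We require that $\conv V$ be at distance less than $t$ from $K_t$, and that $\conv V_j$ have area greater than $(1-t)\mathcal H^{n-1}(D_j)$. These conditions are open in the space of configurations, which is a product of copies of $\R^n$ and of the $\Pi_j$. We may thus take all points rational and impose two more conditions:
\begin{itemize}
\item[(G1)] any $n+1$ points of $V$ which do not all belong to one $V_j$, $j\geq1$, are affinely independent;
\item[(G2)] if $x\neq y$ in $V$ do not belong to one $V_j$, $j\geq1$, then $\langle u,x-y\rangle\neq0$ for all $u\in\Z^n$ with $0<|u|\leq A$.
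\end{itemize}
Indeed, these ask that finitely many polynomials do not vanish, and it suffices to check that none is identically zero.

For (G2) this holds because the $\Pi_j$ are distinct. For (G1), order the points so that the last one either ranges over $\R^n$, or ranges over some $\Pi_j$ while the first one ranges over a different $\Pi_i$. In the second case choose the first point outside $\Pi_j$. The first $n$ points can be chosen affinely independent, since each ranges over a space of dimension at least $n-1$. The hyperplane they span does not contain the range of the last point, which can then be chosen off it.

Let $P:=\conv V$. The sets $F_j:=\conv V_j$, $j\geq1$, are disjoint facets of $P$, with normals $u_j$. Every other facet is a simplex by (G1), so $P$ is indecomposable by Lemma \ref{l:indec}. By (G2), the other facets have primitive normals of length greater than $A$. Their total $\sigma_P$-mass is at most $\mathcal H^{n-1}(\partial P)/A\leq t^2$. On the other hand $\sigma_P(F_j)=(1+o(1))\,tc_j$. Hence $P\to K$ and $t^{-1}\sigma_P\to\sigma$ as $t\to0$.
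\end{proof}

\section{Fans with a thin K\"ahler cone}\label{s:fans}

Throughout this section $n\geq3$. The main step towards Theorem \ref{t:thin} is the following.

\begin{prop}\label{p:force}
Let $P$ be an $n$-dimensional polytope whose normal fan $\Sigma_0$ is rational and projective. There are smooth projective refinements $\Sigma_k$ of $\Sigma_0$ with the following property. Suppose that $Q_k\in\Pol(\Sigma_k)$ converges, along a subsequence, to a compact convex set $Q$. Then:
\begin{itemize}
\item[(i)] $h_Q$ is linear on every cone of $\Sigma_0$;
\item[(ii)] if $Q=P$, then $\sigma_{Q_k}\to\sigma_P$ weakly along the subsequence.
\end{itemize}
\end{prop}

We use three standard facts on star subdivisions \cite[Section 11.1]{CLS}. The star subdivision at a rational vector $c$ removes only the cones containing $c$. It preserves projectivity. Finally, every fan has a smooth refinement, obtained by star subdivisions, which contains all the smooth cones of the original fan \cite[Theorem 11.1.9]{CLS}.

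\subsection{Two-dimensional cones that survive a resolution}

\begin{lemma}\label{l:shadow}
Let $\Sigma$ be a simplicial projective fan in $\R^n$ and let $\varepsilon>0$. There is a smooth projective refinement $\tilde\Sigma$ with the following property. Whenever $a,b$ generate a two-dimensional cone of $\Sigma$, there is a vector $b'$ making an angle less than $\varepsilon$ with $b$ such that $a,b'$ generate a two-dimensional cone of $\tilde\Sigma$.
\end{lemma}

\begin{proof}
Let $a\in\Z^n$ be primitive. We claim that the vectors $b'$ for which $(a,b')$ is part of a basis of $\Z^n$ have dense directions. In a basis with first vector $a$, these are the vectors $(s,y)\in\Z\times\Z^{n-1}$ with $y$ primitive. Take $(s_0,y_0)\in\R\times\R^{n-1}$ with $y_0\neq0$. Since $n-1\geq2$, there are primitive $y_i$ with $|y_i|\to\infty$ and $y_i/|y_i|\to y_0/|y_0|$. If $s_i$ is the integer part of $s_0|y_i|/|y_0|$, the direction of $(s_i,y_i)$ tends to that of $(s_0,y_0)$. This proves the claim.

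Now treat in turn the ordered pairs $(a,b)$ of primitive generators of the two-dimensional cones of $\Sigma$. In the current fan, pick a maximal cone having $\R_+a+\R_+b$ as a face. By the claim, its interior contains a vector $b'$ making an angle less than $\varepsilon$ with $b$, such that $(a,b')$ is part of a basis. Subdivide at $b'$. The new fan is simplicial and projective, and it contains the smooth cone $\R_+a+\R_+b'$. Only a maximal cone has been removed, so all two-dimensional cones are still present and the process can continue.

At the end, take a smooth projective refinement containing all the smooth cones.
\end{proof}

\subsection{Construction of the fans}
For each cone $C\in\Sigma_0$ of dimension at least $3$, fix a facet $\tau(C)$ of $C$ and a vector $c_C$ in the relative interior of $\tau(C)$. Choose rational vectors $c^k_C$ in the relative interior of $C$ with $c_C^k\to c_C$.

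Subdivide $\Sigma_0$ at the vectors $c^k_C$, in order of decreasing dimension of $C$. This is the barycentric subdivision, except that two-dimensional cones are left intact. The resulting fan is simplicial and projective. Its maximal cones are
\begin{equation}\label{e:flag}
C_2+\R_+c^k_{C_3}+\dots+\R_+c^k_{C_n},
\end{equation}
indexed by the flags $\phi=(C_2\subset C_3\subset\dots\subset C_n)$ of cones of $\Sigma_0$ with $\dim C_i=i$.

If $u,u'$ are the primitive generators of $C_2$, set
\[
b_\phi:=u+u'+c_{C_3}+\dots+c_{C_n},\qquad b^k_\phi:=u+u'+c^k_{C_3}+\dots+c^k_{C_n}.
\]
Note that $b_\phi\neq0$, since $C_n$ is strongly convex. Subdivide each cone \eqref{e:flag} at its interior vector $b^k_\phi$. Finally, apply Lemma \ref{l:shadow} with $\varepsilon=1/k$, and call the result $\Sigma_k$.

From now on $Q_k\in\Pol(\Sigma_k)$ and $Q_k\to Q$ along a subsequence. We identify a ray of $\Sigma_0$ with its primitive generator.

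\begin{lemma}\label{l:meet}
Let $u$ be a ray of $\Sigma_0$, and let $b$ be one of the following vectors:
\begin{itemize}
\item[(1)] a ray $u'$ such that $u,u'$ generate a two-dimensional cone of $\Sigma_0$;
\item[(2)] $c_C$, for a cone $C\ni u$ of dimension at least $3$;
\item[(3)] $b_\phi$, for a flag $\phi$ with $u\in C_2$.
\end{itemize}
Then there are points $x_k\in Q_k^u$ all of whose limit points lie in $Q^u\cap Q^b$. In particular $Q^u\cap Q^b\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $b^k$ be $u'$, $c^k_C$ or $b^k_\phi$ respectively. Then $b^k\to b$, and $u,b^k$ generate a two-dimensional cone of the fan to which Lemma \ref{l:shadow} was applied. Hence there are unit vectors $b'_k\to b/|b|$ such that $u,b'_k$ generate a cone of $\Sigma_k$. By the definition of $\Pol(\Sigma_k)$ there is a point $x_k\in Q_k^u\cap Q_k^{b_k'}$. We conclude by (F2).
\end{proof}

\subsection{Convergence of the polytopes}

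\begin{proof}[Proof of Proposition \ref{p:force}(i)]
We prove by induction on $\dim C$ that $h_Q$ is linear on $C\in\Sigma_0$. Dimension one is trivial. Dimension two follows from Lemma \ref{l:meet}(1) and (F1).

Let $\dim C\geq3$, and put $\tau:=\tau(C)$ and $G:=Q^{c_C}$. By induction $h_Q$ is linear on $\tau$. By (F1), $G\subset Q^u$ for every ray $u$ of $\tau$. In particular every element of $\spn\tau$, seen as a linear form, is constant on $G$.

Fix a ray $u_*$ of $C$ outside $\tau$, and let $x\in G$ maximize $\langle u_*,\cdot\rangle$ on $G$. Since $\tau$ is a facet of $C$, any ray $u$ of $C$ outside $\tau$ can be written as
\[
u=su_*+y,\qquad s>0,\quad y\in\spn\tau .
\]
Therefore $x$ also maximizes $\langle u,\cdot\rangle$ on $G$. By Lemma \ref{l:meet}(2), $G$ meets $Q^u$, so this maximum equals $h_Q(u)$. Thus $x\in Q^u$ for all rays $u$ of $C$, and (F1) shows that $h_Q$ is linear on $C$.
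\end{proof}

\subsection{Convergence of the boundary measures}
Hausdorff convergence alone does not control $\sigma_{Q_k}$, because a facet of $P$ could be replaced by facets with nearby but much longer normals. The vectors $b_\phi$ are there to prevent this.

\begin{proof}[Proof of Proposition \ref{p:force}(ii)]
Let $u$ be a ray of $\Sigma_0$ and let $y$ be a vertex of the facet $P^u$. We build a flag $\phi$, starting from the normal cone $C_n:=C_y$. Suppose that $C_i\ni u$ has been chosen, with $i\geq3$. The ray $u$ lies in at least $i-1\geq2$ facets of $C_i$, so we can choose a facet $C_{i-1}\ni u$ different from $\tau(C_i)$.

We have $C_i\cap\spn C_{i-1}=C_{i-1}$, and $C_{i-1}$ does not meet the relative interior of $\tau(C_i)$. Hence $c_{C_i}\notin\spn C_{i-1}$. It follows that $u,u',c_{C_3},\dots,c_{C_n}$ is a basis of $\R^n$ contained in $C_y$. Its sum $b_\phi$ is then interior to $C_y$, and so $P^{b_\phi}=\{y\}$. By Lemma \ref{l:meet}(3), there are points $x_k\in Q^u_k$ with $x_k\to y$.

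This holds for every vertex of $P^u$. By convexity and (F2), $Q_k^u\to P^u$ in the Hausdorff distance. These convex sets lie in parallel hyperplanes, so $Q_k^u$ is eventually a facet with normal $u$, and
\[
\mathcal H^{n-1}|_{Q^u_k}\longrightarrow\mathcal H^{n-1}|_{P^u}\quad\text{weakly}.
\]
Surface area is continuous on convex bodies, so
\[
\mathcal H^{n-1}(\partial Q_k)\longrightarrow\mathcal H^{n-1}(\partial P)=\sum_u\mathcal H^{n-1}(P^u).
\]
Therefore the facets of $Q_k$ whose normals are not rays of $\Sigma_0$ have total area tending to $0$. Their primitive normals have length at least $1$, so their total $\sigma_{Q_k}$-mass tends to $0$ as well.
\end{proof}

It remains to combine the two propositions.

\begin{proof}[Proof of Theorem \ref{t:thin}]
Fix a distance $d$ on pairs formed by a convex body and a probability measure, inducing Hausdorff convergence of the bodies and weak convergence of the measures. We call a polytope \emph{normalized} if it has the volume and the barycenter of $K$. Let $P_j$ be given by Proposition \ref{p:approx}. After applying homotheties which tend to the identity, we may assume that the $P_j$ are normalized.

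Fix $P=P_j$, and let $\Sigma_k$ be the fans of Proposition \ref{p:force}. We claim that
\begin{equation}\label{e:sup}
\sup\big\{d\big((Q,\bar\sigma_Q),(P,\bar\sigma_P)\big)\ :\ Q\in\Pol(\Sigma_k)\text{ normalized}\big\}\longrightarrow0\quad\text{as }k\to\infty.
\end{equation}
Take any normalized $Q_k\in\Pol(\Sigma_k)$, along any subsequence. Let $\hat Q_k$ be the homothetic copy of $Q_k$ with diameter $1$ and barycenter $0$. A further subsequence of $\hat Q_k$ converges to a compact convex set $\hat Q$ of diameter $1$. By Proposition \ref{p:force}(i) and indecomposability, $\hat Q=\lambda P+x_0$, and $\lambda>0$ because $\hat Q$ is not a point. Volume and barycenter are continuous on convex bodies, so $Q_k\to P$. Then $\bar\sigma_{Q_k}\to\bar\sigma_P$ by Proposition \ref{p:force}(ii). This proves \eqref{e:sup}.

For each $j$, choose a fan for which the supremum in \eqref{e:sup} is at most $1/j$. These fans have the required property.
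\end{proof}

\section{Non-existence of weighted extremal metrics}\label{s:non}

We first recall why \eqref{e:F} is an obstruction. The argument is Donaldson's \cite{Don}, extended to weights in \cite{Lah}.

\begin{lemma}\label{l:obstruction}
If the class with polytope $Q$ contains a $(\vv,\ww)$-extremal metric, then $\F_{\vv,\ww}(f)\geq0$ for every convex function $f$ on $\R^n$.
\end{lemma}

\begin{proof}
For smooth $f$, two integrations by parts and the boundary conditions satisfied by $(H_{ij})$ give (see \cite{Don,Lah})
\[
2\int_{\partial Q}f\,\vv\,d\sigma_Q-\int_Qf\,\Scal_\vv(\omega)\,dx=\int_Q\vv\sum_{i,j}H_{ij}\,\partial_i\partial_jf\,dx .
\]
Taking $f$ affine shows that $\ell=\ell_{\vv,\ww}$ in \eqref{e:extremal}. The right-hand side is nonnegative when $f$ is convex. The general case follows by mollifying $f$.
\end{proof}

Let $K$ be the closed unit ball and fix $p\in\partial K$. Let $\Sigma_k$ be the fans given by Theorem \ref{t:thin} for $(K,\delta_p)$.

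\begin{prop}\label{p:unstable}
Given $\Lambda\geq1$, the following holds for all large $k$. For every $Q\in\Pol(\Sigma_k)$ and all weights on $Q$ with $\max\vv\leq\Lambda\min\vv$ and $\max\ww\leq\Lambda\min\ww$, there is a crease $f$ such that $\F_{\vv,\ww}(f)<0$.
\end{prop}

\begin{proof}
Suppose not. Along a subsequence we find $Q_k\in\Pol(\Sigma_k)$ and weights $\vv_k,\ww_k$ satisfying the bounds, such that $\F_k:=\F_{\vv_k,\ww_k}$ is nonnegative on creases. This property is unchanged if we transport the data by a homothety, or multiply a weight by a positive constant. So we may assume that $Q_k$ is normalized, that $\nu_k:=2\vv_k\sigma_{Q_k}$ is a probability measure, and that $\max\ww_k=1$.

By Theorem \ref{t:thin}, $Q_k\to K$ and $\bar\sigma_{Q_k}\to\delta_p$. Since $\nu_k\leq\Lambda\bar\sigma_{Q_k}$, we get $\nu_k\to\delta_p$. Passing to a subsequence, $\ww_k\mathbf 1_{Q_k}$ converges weakly-$*$ in $L^\infty(\R^n)$ to a function $\ww$ with
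\[
\Lambda^{-1}\mathbf 1_K\leq\ww\leq\mathbf 1_K .
\]
The affine function $\ell_k:=\ell_{\vv_k,\ww_k}$ solves the linear system
\[
\int_{Q_k}g\,\ell_k\,\ww_k\,dx=\int g\,d\nu_k\qquad\text{for all affine }g.
\]
The matrix of this system converges to the Gram matrix of $1,x_1,\dots,x_n$ in $L^2(\ww\,dx)$, which is invertible. Hence $\ell_k$ converges to an affine function $\ell$, and $\int_K\ell\,\ww\,dx=1$.

In particular $\ell$ is positive somewhere on $K$, and therefore on a nonempty open subset of the sphere $\partial K$. Choose $q\neq p$ in this subset. For small $\eta>0$, the cap $K\cap\{\langle q,x\rangle\geq1-\eta\}$ is contained in $\{\ell>0\}$ and does not contain $p$. The crease $f=\max(0,\langle q,x\rangle-1+\eta)$ then satisfies
\[
\lim_{k\to\infty}\F_k(f)=f(p)-\int_Kf\,\ell\,\ww\,dx=-\int_Kf\,\ell\,\ww\,dx<0 .
\]
This contradicts $\F_k(f)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
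Let $X$ be the toric manifold of $\Sigma_k$, with $k$ large. The blow-up of a connected invariant submanifold of codimension at least $3$ is the star subdivision at a vector in the relative interior of a cone of dimension at least $3$. It removes no two-dimensional cone. So the polytope $Q$ of any K\"ahler class on any $X'$ belongs to $\Pol(\Sigma_k)$, and (ii) follows from Proposition \ref{p:unstable} and Lemma \ref{l:obstruction}.

For (i), normalize $Q$. By Theorem \ref{t:thin}, for $k$ large $Q$ is so close to the unit ball that it contains a ball of radius $1/2$ and all its facets have diameter less than $1$. By Demazure's theorem \cite{Dem}, if $\mathrm{Aut}^0(X')\neq\T^{\mathbb C}$, there are $m\in\Z^n$ and a facet $F$ with
\[
\langle u_F,m\rangle=1,\qquad\langle u_{F'},m\rangle\leq0\ \text{ for all facets }F'\neq F .
\]
Every half-line $x+\R_+m$ with $x\in Q$ then leaves $Q$ through $F$. Thus $Q$ and $F$ have the same orthogonal projection along $m$, which forces $\operatorname{diam}F\geq1$. This is a contradiction.

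Finally, suppose that $X'$ carries an extremal K\"ahler metric, not assumed to be invariant. By Calabi's theorem \cite{Cal}, it is invariant under a maximal compact connected subgroup of $\mathrm{Aut}^0(X')$. By (i) this subgroup is $\T$. The scalar curvature is a Killing potential, hence an affine function of the moment map. The metric is therefore $(1,1)$-extremal, which contradicts (ii).
\end{proof}

\begin{remark}
The proof relies on compactness and gives no bound on the Picard number of $X$. It also does not decide whether every toric \emph{Fano} manifold has an extremal class.
\end{remark}

\section{Applications}\label{s:app}

\subsection{Instability of all polarizations}

\begin{proof}[Proof of Corollary \ref{c:unstable}]
Fix a K\"ahler class with polytope $Q$, and a crease $f$ with $\F_{1,1}(f)<0$. The inequality is strict, so we may assume that $f$ has rational coefficients. If the class is a polarization, $f$ defines a toric test configuration whose relative Donaldson--Futaki invariant is a positive multiple of $\F_{1,1}(f)$ \cite{Don,ZZ}. This proves the first assertion.

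Up to a positive factor and an additive constant, the relative Mabuchi energy of a symplectic potential $\psi$ is \cite{Don,ZZ}
\[
\mathbf M(\psi)=\F_{1,1}(\psi)-\int_Q\log\det\mathrm{Hess}\,\psi\,dx .
\]
Mollify $f$ to get a smooth convex function $\tilde f$ with $\F_{1,1}(\tilde f)<0$. For $s\geq0$ the function $\psi+s\tilde f$ is again a symplectic potential, and
\[
\mathbf M(\psi+s\tilde f)\leq\mathbf M(\psi)+s\,\F_{1,1}(\tilde f)\longrightarrow-\infty\qquad\text{as }s\to\infty.\qedhere
\]
\end{proof}

\subsection{Extremal fibrations with prescribed fiber}
Let $P$ be the polytope of $(X,\alpha)$, translated so that $0$ is an interior point. We use the following existence theorem. For the polynomial weights that occur below, see also \cite{Jub,AJL}.

\begin{theorem}[{\cite[Corollary 1.4]{DJL}}]\label{t:DJL}
Let $\vv>0$ and $\tilde\ww$ be smooth functions on $P$, with $\vv$ log-concave. Suppose that the functional
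\[
f\longmapsto2\int_{\partial P}f\,\vv\,d\sigma_P-\int_Pf\,\tilde\ww\,dx
\]
vanishes on affine functions. Suppose also that, for some $\lambda>0$, it is at least $\lambda\int_Pf\,dx$ for every continuous convex $f$ which is smooth in the interior and satisfies $f\geq f(0)=0$. Then $\alpha$ contains a $\T$-invariant K\"ahler metric with $\Scal_\vv(\omega)=\tilde\ww$.
\end{theorem}

Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$ and $e_0:=-(e_1+\dots+e_n)$. Fix $R>0$ such that the functions $\zeta_a:=R+\langle e_a,\cdot\rangle$, $0\leq a\leq n$, are positive on $P$. Set
\[
\rho:=\prod_{a=0}^n\frac{\zeta_a}{R},\qquad\pp:=\rho^N,\qquad W:=N(N+1)\sum_{a=0}^n\frac1{\zeta_a}.
\]
Let $\omega_a$ be the Fubini--Study form on the $a$-th factor of $(\PP^N)^{n+1}$, normalized by $\mathrm{Ric}(\omega_a)=(N+1)\omega_a$. Let $Y$ be the $X$-bundle associated with the principal $\T$-bundle of curvature $\sum_a\omega_a\otimes e_a$. It is a toric manifold. By \cite[Section 5]{AJL}, a $\T$-invariant metric $\omega$ on $X$ with moment polytope $P$ induces a K\"ahler metric $\tilde\omega$ on $Y$. This metric restricts to $\omega$ on the fibers, and
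\begin{equation}\label{e:scalY}
\Scal(\tilde\omega)=\frac{\Scal_\pp(\omega)}{\pp}+2W .
\end{equation}
It is extremal whenever the right-hand side is an affine function on $P$.

The weight $\pp$ concentrates at $0$ as $N\to\infty$. We will compare $P$ with the simplex $S:=\{\zeta_0,\dots,\zeta_n\geq0\}$. Since $\sum_a\zeta_a=(n+1)R$, the log-concave function $\rho$ attains its maximum $1$ on $S$ only at $0$. Put $\theta:=\max_{\partial P}\rho<1$, so that $\rho\leq\theta$ on $S\setminus P$. Fix $r>0$ such that the closed ball $B_{2r}$ lies in the interior of $P$ and
\[
\vartheta:=\min_{B_{2r}}\rho>\theta .
\]
Finally, set $c:=(N+1)/R$, $\beta:=c\,(n+N(n+1))$, and
\[
\mathcal G(f):=\int_{\partial P}f\,\pp\,d\sigma_P+\int_P(W-\beta)f\,\pp\,dx .
\]
Below, $C$ denotes constants independent of $N$ and $f$. The next lemma adapts the radial integration by parts of \cite{Don,ZZ}.

\begin{lemma}\label{l:G}
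\begin{itemize}
\item[(i)] Let $\ell_N$ be the affine function such that $\mathcal G(g)=\int_Pg\,\ell_N\,\pp\,dx$ for all affine $g$. Then $\sup_P|\ell_N|\to0$ as $N\to\infty$.
\item[(ii)] For large $N$, we have $\mathcal G(f)\geq2\int_Pf\,\pp\,dx$ for every continuous convex $f$ which is smooth in the interior and satisfies $f\geq f(0)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
A direct computation gives
\[
\operatorname{div}(\pp\,x)=\pp\Big(n+N(n+1)-NR\sum_a\zeta_a^{-1}\Big),
\]
that is, $(W-\beta)\pp=-c\operatorname{div}(\pp\,x)$. Since $\pp\leq\theta^N$ on $\partial P$, the divergence theorem shows that every Lipschitz function $g$ satisfies
\begin{equation}\label{e:div}
\Big|\mathcal G(g)-c\int_P\langle x,\nabla g\rangle\,\pp\,dx\Big|\leq CN\theta^N\sup_P|g| .
\end{equation}

(i) The linear maps permuting the $\zeta_a$ preserve the measure $\pp\,dx$ on $S$, so its barycenter is $0$. For affine $g$, the integral in \eqref{e:div} is thus the opposite of the same integral over $S\setminus P$, where $\pp\leq\theta^N$. Hence $|\mathcal G(g)|\leq CN\theta^N\sup_P|g|$. Taking $g=\ell_N$, we get
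\[
\vartheta^N\int_{B_{2r}}\ell_N^2\,dx\leq\mathcal G(\ell_N)\leq CN\theta^N\sup_P|\ell_N| .
\]
All norms on affine functions are equivalent, so $\sup_P|\ell_N|\leq CN(\theta/\vartheta)^N\to0$.

(ii) The function $\sum_a\zeta_a^{-1}$ is strictly convex, with minimum $(n+1)/R$ at $0$. So there is $\kappa>0$, independent of $N$, such that
\[
W-\beta\geq N(N+1)\kappa-n(N+1)/R\qquad\text{on }P\setminus B_r .
\]
Take $N$ so large that the right-hand side and $c$ are both at least $3$.

Let $f_1$ be the supremum of the tangent affine functions of $f$ at the points of $B_r$. It is convex and Lipschitz, it equals $f$ on $B_r$, and $0\leq f_1\leq f$. The function $f-f_1$ is nonnegative and vanishes on $B_r$, so
\begin{equation}\label{e:outer}
\mathcal G(f-f_1)\geq3\int_P(f-f_1)\,\pp\,dx .
\end{equation}
The interior gradient estimate for nonnegative convex functions gives
\[
\sup_Pf_1\leq C\sup_{B_r}|\nabla f|\leq C\int_{B_{2r}}f\,dx\leq C\vartheta^{-N}\int_Pf\,\pp\,dx .
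\]
By convexity $\langle x,\nabla f_1\rangle\geq f_1$ almost everywhere, so \eqref{e:div} yields
\begin{equation}\label{e:inner}
\mathcal G(f_1)\geq3\int_Pf_1\,\pp\,dx-CN(\theta/\vartheta)^N\int_Pf\,\pp\,dx .
\end{equation}
Adding \eqref{e:outer} and \eqref{e:inner} proves (ii) for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fiber}]
Take $\vv=\pp$, which is positive and log-concave on $P$, and $\tilde\ww=2(\beta+\ell_N-W)\pp$. The functional of Theorem \ref{t:DJL} is
\[
f\longmapsto2\mathcal G(f)-2\int_Pf\,\ell_N\,\pp\,dx .
\]
It vanishes on affine functions by the definition of $\ell_N$. By Lemma \ref{l:G}, for large $N$ it is at least $2(\min_P\pp)\int_Pf\,dx$ on the convex functions considered there. Theorem \ref{t:DJL} provides $\omega\in\alpha$ with $\Scal_\pp(\omega)=\tilde\ww$. By \eqref{e:scalY},
\[
\Scal(\tilde\omega)=2(\beta+\ell_N),
\]
so $\tilde\omega$ is extremal. The last assertion follows by taking for $X$ a manifold given by Theorem \ref{t:main}.
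\end{proof}

\end{document}
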